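# Hilbert's tenth problem for the maximal abelian extension of $\mathbb C(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Z$ is a diophantine subset of the maximal abelian extension of $\mathbb C(t)$, and of that of any complex function field. Hence Hilbert's tenth problem for these fields has a negative answer, and their first-order theories are undecidable.

**Résumé.** Nous montrons que $\mathbb Z$ est une partie diophantienne de l'extension abélienne maximale de $\mathbb C(t)$, ainsi que de celle de tout corps de fonctions complexe. Le dixième problème de Hilbert a donc une réponse négative pour ces corps, et leurs théories du premier ordre sont indécidables.

MSC2020: Primary 11U05; Secondary 12L05, 14H05, 14K12

Keywords: Hilbert's tenth problem, abelian extensions, degeneration of elliptic curves

## Contents

§1. The sets $D_q$

§2. Main results and their proofs

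§3. Abelian covers of curves

§4. Complements

## Introduction

We give a diophantine definition of $\mathbb Z$ in the maximal abelian extension $\mathbb C(t)^{\rm ab}$ of $\mathbb C(t)$. Hilbert's tenth problem is known to be unsolvable for $\mathbb R(t)$ (Denef [De]), for $\mathbb F_q(t)$ with $q$ odd (Pheidas [Ph]), and for complex function fields in at least two variables (Kim–Roush [KR], Eisenträger [E]); see also [MB]. In characteristic $0$, these proofs detect a valuation by the isotropy of quadratic forms. This tool is not available in an algebraic extension of $\mathbb C(t)$, which is a $C_1$-field. We use instead the $2$-descent on an elliptic curve with constant coefficients, and we detect the valuations *of the constant field* at which this curve degenerates. The group law is essential here, since it packs arbitrarily many explicit points into one solution of a fixed equation.

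Let $F$ be a finitely generated transcendental extension of $\mathbb C$. Our results for $F^{\rm ab}$ are these.

(1) $\mathbb Z$ is diophantine in $F^{\rm ab}$. Consequently, for some finitely generated subring $R\subset F^{\rm ab}$, no algorithm decides whether a system of polynomial equations over $R$ has a solution in $F^{\rm ab}$ (Theorems 2.1.1 and 2.1.2).

(2) The first-order theory of $F^{\rm ab}$ in the language of rings, without parameters, is undecidable (Theorem 2.1.3).

Both statements also hold for the finite extensions of $F^{\rm ab}$, and for all fields between $\mathbb C(t)(\sqrt{t-c}\ ;\ c\in\mathbb C)$ and $\mathbb C(t)^{\rm ab}$.

The decision problems for $\mathbb C(t)$ itself are old and remain open (see [Ko], [Sc]); we do not settle them. Recently Dembner and Franklin [DF] proved that $\mathbb C(t)$ has the strict order property, by interpreting a relation defined by isogenies. Conant, Freitag, Terry and Ye [CFTY] obtain this property with an existential formula whose parameters are transcendental constants. Undecidability is known for various infinite algebraic extensions of global fields (for example [MUV], [MRS], [MSU]). To our knowledge, neither (1) nor (2) was known for $\mathbb C(t)^{\rm ab}$, which is a geometric analogue of $\mathbb Q^{\rm ab}$.

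Several ingredients have earlier models.

- Valuations obstruct abelian and solvable points in the theorem of Frey and Prestel ([FJ] Section 11.5) and in [Pá] and [Cl].
- Square roots which generate non-abelian central extensions of an abelian extension are studied in [A].
- Recovering $n$ from $(s^n-1)/(s-1)$ by evaluation at $s=1$ is a classical device, used in another form in [De].
- Lemma 2.3.2 is an elementary case of the group configuration (cf. [EH]).
- Proposition 3.1.1 is modelled on Pirola's theorem [Pi] that a very general abelian variety of dimension at least $3$ contains no hyperelliptic curve.

Section 1 defines certain subsets $D_q$ of $\mathbb C$ and bounds them from below and from above. Section 2 states the theorems and deduces them from these two bounds. It uses the fact that $\mathbb C$ is diophantine in $F^{\rm ab}$, which we prove in Section 3 by Hodge theory. Section 4 contains a geometric reformulation and some remarks on the scope of the method.

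## 1. The sets $D_q$

### 1.1. $F$, $K$ and $t$

**1.1.1.** Throughout, $F$ is a finitely generated extension of $\mathbb C$, $t$ is an element of $F\smallsetminus\mathbb C$, and $K$ is a field such that $\mathbb C(t)\subset K\subset F^{\rm ab}$ and

$(*)$ $t-c$ is a square in $K$ for every $c\in\mathbb C$.

The field $F^{\rm ab}$ is an example. So is a finite extension of $F^{\rm ab}$ after enlarging $F$, because it is contained in $(F')^{\rm ab}$ for a finite extension $F'$ of $F$.

**1.1.2.** Let $X$ be a smooth projective model of $F$. The condition $(*)$ is unchanged if we replace $t$ by $at+b$ with $a\in\mathbb C^\times$, $b\in\mathbb C$. By generic smoothness, we may therefore assume that there are prime divisors $Z_0,Z_1$ on $X$ such that
$$\operatorname{ord}_{Z_0}(t)=1,\qquad \operatorname{ord}_{Z_1}(t-1)=1.$$
Let $k_0\subset\mathbb C$ be the algebraic closure of a finitely generated field over which $X,t,Z_0,Z_1$ are defined. Let $X_0$ be the model of $X$ over $k_0$, and let $F_0=k_0(X_0)$. Thus $t\in F_0$, and $F$ is the field of fractions of $\mathbb C\otimes_{k_0}F_0$.

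**1.1.3.** A subset of $K^m$ is *diophantine* if it is the image, under a coordinate projection, of the set of solutions in $K^{m+n}$ of finitely many polynomial equations with coefficients in $K$. Diophantine sets are stable under finite intersections, projections, and inverse images by polynomial maps. The condition $r\ne0$ is diophantine.

### 1.2. Square classes and descent

For $x\in K^\times$, let $[x]$ be its class in $K^\times/K^{\times2}$. Note that $[c]=1$ for $c\in\mathbb C^\times$.

**1.2.1.** Let $\mathcal U=\{at+b\mid a\in\mathbb C^\times,\ b\in\mathbb C\}$. For $u\in\mathcal U$, the condition $(*)$ gives $\alpha,\beta\in K$ with $\alpha^2=u$ and $\beta^2=u-1$. We have $(\alpha+\beta)(\alpha-\beta)=1$. Put
$$\tau(u)=[\alpha+\beta].$$
Changing the signs of $\alpha$ and $\beta$ replaces $\alpha+\beta$ by $\pm(\alpha+\beta)^{\pm1}$, so $\tau(u)$ is well defined. Since $(i\beta)^2=1-u$ and $(i\alpha)^2=(1-u)-1$, we have
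$$\tau(1-u)=\tau(u).$$

**1.2.2.** For $q\in\mathbb C\smallsetminus\{0,1\}$, let $E_q$ be the elliptic curve $y^2=x(x-1)(x-q)$. The map $E_q(K)\to K^\times/K^{\times2}$ which sends $(x,y)$ to $[x]$ for $x\neq0$, sends $(0,0)$ to $[q]=1$, and sends the origin to $1$, is a homomorphism ([Si] Chapter X, Section 1). Let $S_q$ be its image. The trivial class is also the image of $(1,0)$. Hence the subgroup $S_q$ is given by
$$S_q=\{[x]\mid x\in K^\times,\ \ y^2=x(x-1)(x-q)\text{ for some }y\in K\}.$$

**1.2.3.** We define
$$D'_q=\{z\in\mathbb C\mid \tau(t)\tau(t+z)\in S_q\},\qquad D_q=D'_q\cap(-D'_q).$$
Explicitly, an element $z\in\mathbb C$ belongs to $D'_q$ if and only if there are $\alpha,\beta,\alpha',\beta',r,x,y\in K$ such that
$$\alpha^2=t,\quad\beta^2=t-1,\quad\alpha'^2=t+z,\quad\beta'^2=t+z-1,\quad r\neq0,$$
$$x=(\alpha+\beta)(\alpha'+\beta')r^2,\qquad y^2=x(x-1)(x-q).$$

### 1.3. The lower bound

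**1.3.1. Lemma.** *For every $u\in\mathcal U$, we have $\tau(u)\tau(u/q)\in S_q$.*

*Proof.* For $e\in\{0,1,q\}$, take $r_e\in K$ with $r_e^2=u-e$. Put $x=(r_0+r_1)(r_0+r_q)$. Since $r_0^2-r_1^2=1$ and $r_0^2-r_q^2=q$, we have $x\ne0$ and
$$x-1=(r_0+r_1)(r_1+r_q),\qquad x-q=(r_0+r_q)(r_1+r_q).$$
(These are the classical formulas for halving a point.) Hence $x(x-1)(x-q)$ is a square, and $[x]\in S_q$.

We have $[r_0+r_1]=\tau(u)$. Also, $r_0/\sqrt q$ and $r_q/\sqrt q$ are square roots of $u/q$ and $u/q-1$, so $[r_0+r_q]=\tau(u/q)$. ∎

**1.3.2. Proposition.** *We have $(q-1)\,\mathbb Z[q,q^{-1}]\subset D_q$.*

*Proof.* The group of affine maps $u\mapsto au+b$ ($a\in\mathbb C^\times$, $b\in\mathbb C$) acts on $\mathcal U$. Let $\Delta$ be the set of affine maps $h$ such that
$$\tau(h(u))\equiv\tau(u)\pmod{S_q}\quad\text{for all }u\in\mathcal U.$$
Since $S_q$ is a group, $\Delta$ is a subgroup. It contains $\rho\colon u\mapsto1-u$ by 1.2.1, and $\mu\colon u\mapsto qu$ by Lemma 1.3.1.

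The element $\rho\mu\rho\mu^{-1}$ is the translation by $1-q$. Its conjugate by $\mu^j$ ($j\in\mathbb Z$) is the translation by $(1-q)q^j$. Hence $\Delta$ contains the translations by $z$ and $-z$ for every $z\in(q-1)\mathbb Z[q,q^{-1}]$. Applying them to $u=t$ gives $z\in D_q$. ∎

### 1.4. The upper bound

Valuations are written additively and may have any rank, and $v(0)=\infty$.

**1.4.1. Proposition.** *Let $v$ be a valuation of $\mathbb C$ which is trivial on $k_0$ and satisfies $v(q-1)>0$. Then $v(z)>0$ for every $z\in D_q$.*

We first prove a lemma.

**1.4.2. Lemma.** *Let $M$ be a field of characteristic $0$ containing a square root $i$ of $-1$, and let $M'/M$ be an abelian extension. Let $\alpha,\beta,\alpha',\beta'\in M'$ have their squares in $M$, and assume $\alpha^2-\beta^2=\alpha'^2-\beta'^2=1$. Assume that there are $\sigma,\iota\in\operatorname{Gal}(M'/M)$ satisfying the following.*

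(i) *$\sigma\beta=-\beta$, and $\sigma$ fixes $\alpha,\alpha',\beta'$.*

(ii) *$\iota\alpha=-\alpha$ and $\iota\beta=\beta$.*

*Then $(\alpha+\beta)(\alpha'+\beta')$ is not a square in $M'$.*

*Proof.* Put $\xi=\alpha+\beta$ and $\xi'=\alpha'+\beta'$. Then
$$\sigma\xi=\xi^{-1},\qquad\iota\xi=-\xi^{-1},\qquad\sigma\xi'=\xi'.$$
Since $\iota$ acts on $\alpha'$ and $\beta'$ by signs, $\iota\xi'$ is one of $\pm\xi'^{\pm1}$. Thus $\iota\xi'=\lambda^2\xi'$ for some $\lambda\in\{1,\ i,\ \xi'^{-1},\ i\xi'^{-1}\}$, and $\sigma\lambda=\lambda$.

Suppose $\eta^2=\xi\xi'$ with $\eta\in M'$. There are signs $\varepsilon,\varepsilon'$ such that
$$\sigma\eta=\varepsilon\,\xi^{-1}\eta,\qquad\iota\eta=\varepsilon'i\lambda\,\xi^{-1}\eta.$$
Then
$$\sigma\iota\eta=\varepsilon'i\lambda\,\xi\cdot\varepsilon\xi^{-1}\eta=\varepsilon\varepsilon'i\lambda\eta,\qquad
\iota\sigma\eta=\varepsilon(-\xi)\cdot\varepsilon'i\lambda\xi^{-1}\eta=-\varepsilon\varepsilon'i\lambda\eta.$$
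This contradicts $\sigma\iota=\iota\sigma$. ∎

The proof of Proposition 1.4.1 is given in 1.4.3–1.4.5.

**1.4.3.** Let $\kappa\supset k_0$ be the residue field of $v$. We extend $v$ to $F$ by the Gauss rule
$$w\Big(\sum_jc_jf_j\Big)=\min_jv(c_j),$$
where $c_j\in\mathbb C$ and the $f_j\in F_0$ are linearly independent over $k_0$. This is well defined because $v$ is trivial on $k_0$. It gives a valuation because $\kappa\otimes_{k_0}F_0$ is an integral domain. It is trivial on $F_0$, and its residue field $M$ is the function field of $X_0\otimes_{k_0}\kappa$. We denote the image of $t$ in $M$ again by $t$.

Extend $w$ to $F^{\rm ab}$, with maximal ideal $\mathfrak m$ and residue field $M'$. The residue characteristic is $0$, so $M'/M$ is Galois, and its group is a quotient of the decomposition group ([EP] Chapter 5). Hence $M'/M$ is abelian.

The divisors $Z_0$ and $Z_1$ give discrete valuations $\operatorname{ord}_0$ and $\operatorname{ord}_1$ of $M$, trivial on $\kappa$, such that $\operatorname{ord}_0(t)=\operatorname{ord}_1(t-1)=1$. By Kummer theory, there are $\iota,\sigma\in\operatorname{Gal}(M'/M)$ such that
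$$\iota a=(-1)^{\operatorname{ord}_0(a^2)}a,\qquad\sigma a=(-1)^{\operatorname{ord}_1(a^2)}a$$
for all $a\in M'^\times$ with $a^2\in M$.

**1.4.4.** Let $N=(F^{\rm ab})^{\times2}\cdot(1+\mathfrak m)$. This is a subgroup of $(F^{\rm ab})^\times$ containing $\mathbb C^\times$. If a unit for $w$ belongs to $N$, its residue is a square in $M'$.

We claim that if $x\in K^\times$ and $y\in K$ satisfy $y^2=x(x-1)(x-q)$, then $x\in N$. If $w(x-1)>0$, this is clear. If $w(x-1)\le0$, then
$$e:=\frac{x-q}{x-1}=1-\frac{q-1}{x-1}\in1+\mathfrak m,$$
and so $x=\big(y/(x-1)\big)^2e^{-1}\in N$.

**1.4.5.** Let $z\in D'_q$, and take $\alpha,\beta,\alpha',\beta'$ as in 1.2.3. By 1.4.4,
$$(\alpha+\beta)(\alpha'+\beta')\in N,$$
and this remains true if we change the signs of the square roots. The elements $\alpha\pm\beta$ are integral and their product is $1$, so they are units. We denote residues by a bar.

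Suppose $v(z)<0$. Take $\zeta\in\mathbb C$ with $\zeta^2=z$. The squares of $\alpha'/\zeta$ and $\beta'/\zeta$ belong to $1+\mathfrak m$. After changing signs, we may assume that these two elements themselves belong to $1+\mathfrak m$. Then $\alpha'+\beta'\in2\zeta(1+\mathfrak m)\subset N$. Hence $\bar\alpha+\bar\beta$ is a square in $M'$. This contradicts Lemma 1.4.2, applied to $(\bar\alpha,\bar\beta,1,0)$ and to $\sigma,\iota$ of 1.4.3.

Thus $v(z)\ge0$. Then $\alpha'+\beta'$ is also a unit, and $(\bar\alpha+\bar\beta)(\bar\alpha'+\bar\beta')$ is a square in $M'$. If $\bar z\notin\{0,-1\}$, then $\operatorname{ord}_1$ vanishes on $t$, on $t+\bar z$ and on $t+\bar z-1$. In that case Lemma 1.4.2 applies to $(\bar\alpha,\bar\beta,\bar\alpha',\bar\beta')$ and gives a contradiction. Hence $\bar z\in\{0,-1\}$.

If $z\in D_q$, the same conclusion holds for $-z$, and so $\bar z=0$. This proves Proposition 1.4.1.

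## 2. Main results and their proofs

### 2.1. Statements

Let $K$ be any field as in 1.1.1.

**2.1.1. Theorem.** *$\mathbb Z$ is a diophantine subset of $K$.*

**2.1.2. Theorem.** *There is a finitely generated subring $R$ of $K$ for which no algorithm decides whether a finite system of polynomial equations with coefficients in $R$ has a solution in $K$.*

Here the elements of $R$ are given as integer polynomials in a fixed set of generators.

**2.1.3. Theorem.** *The first-order theory of $K$ in the language $(+,\cdot,0,1)$ is undecidable.*

### 2.2. The constants

The following is proved in Section 3.

**2.2.1. Proposition.** *There is a complex abelian variety $A\neq0$ such that $A(F^{\rm ab})=A(\mathbb C)$.*

**2.2.2. Corollary.** *$\mathbb C$ is diophantine in $K$. So is $D_q$ for every $q\in\mathbb C\smallsetminus\{0,1\}$.*

*Proof.* Let $A^\circ$ be a nonempty affine open subset of $A$. By Noether normalization, there is a morphism $h\colon A^\circ\to\mathbb A^1$ which is surjective on complex points. Then $h(A^\circ(K))=h(A^\circ(\mathbb C))=\mathbb C$, so $\mathbb C$ is diophantine. The second assertion follows from the equations in 1.2.3. ∎

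### 2.3. Powers of a transcendental number

For a subfield $L$ of $\mathbb C$, let $\overline L$ be its algebraic closure in $\mathbb C$. We fix $s,s'\in\mathbb C$ which are algebraically independent over $k_0$. Then $\overline{k_0(s)}\cap\overline{k_0(s')}=k_0$.

**2.3.1. Lemma.** *Let $q\in\mathbb C\smallsetminus k_0$ and $z\in D_q$. Then $z\in\overline{k_0(q)}$, and $z$ vanishes at every place of the function field $k_0(q,z)/k_0$ lying over $q=1$.*

*Proof.* Every valuation of a subfield of $\mathbb C$ extends to $\mathbb C$. If $z$ were transcendental over $k_0(q)$, the $(q-1)$-adic valuation $v$ of $k_0(z)(q)$ would satisfy $v(q-1)>0$ and $v(z)=0$. This contradicts Proposition 1.4.1. The second assertion follows directly from the same proposition. ∎

**2.3.2. Lemma.** *For $x,x'\in K$, the following are equivalent.*

(i) *$x-1\in D_s$, $\ x'-1\in D_{s'}$, and $xx'-1\in D_{ss'}$.*

(ii) *$(x,x')=(s^n,s'^n)$ for some $n\in\mathbb Z$.*

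*Proof.* By Proposition 1.3.2, (ii) implies (i).

Assume (i). By Lemma 2.3.1, $x$ and $x'$ are nonzero, and
$$x\in\overline{k_0(s)},\qquad x'\in\overline{k_0(s')},\qquad xx'\in\overline{k_0(ss')}.$$
Extend the $k_0$-derivations $\partial=s\,\partial/\partial s$ and $\partial'=s'\,\partial/\partial s'$ to $\overline{k_0(s,s')}$. Then $\partial x'=\partial'x=0$. The derivation $\partial-\partial'$ kills $ss'$, and hence kills $xx'$. Therefore
$$\frac{\partial x}{x}=\frac{\partial'x'}{x'}.$$
Call this element $n$. It belongs to $\overline{k_0(s)}\cap\overline{k_0(s')}=k_0$.

In the function field $L=k_0(s,x)$ we have $dx/x=n\,ds/s$. Taking residues at a place $P$ over $s=0$ gives $\operatorname{ord}_P(x)=n\operatorname{ord}_P(s)$. Thus $n=l/m$ with $l,m\in\mathbb Z$ and $m\ge1$. The differential of $x^ms^{-l}$ is zero, so $x^m\in k_0^\times s^l$. In particular, $L/k_0(s)$ is Galois, and each element of its group multiplies $x$ by a root of unity $\zeta$.

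By Lemma 2.3.1, $x$ takes the value $1$ at *all* places of $L$ over $s=1$. The Galois group permutes these places, so every conjugate $\zeta x$ also takes the value $1$ at them. Hence $\zeta=1$, and $x\in k_0(s)$.

It follows that $n=\operatorname{ord}_{s=0}(x)\in\mathbb Z$ and $x\in k_0^\times s^n$. Evaluating at $s=1$ gives $x=s^n$. The same argument gives $x'=s'^n$. ∎

### 2.4. Proofs of the theorems

**2.4.1.** We prove Theorem 2.1.1. Let $J$ be the set of $n\in K$ for which there are $x,x'\in K$ satisfying (i) of Lemma 2.3.2 and
$$\frac{x-1}{s-1}-n\in D_s,\qquad\frac{x'-1}{s'-1}-n\in D_{s'}.$$
By Corollary 2.2.2, $J$ is diophantine. We show that $J=\mathbb Z$.

Let $n\in\mathbb Z$, and take $(x,x')=(s^n,s'^n)$. The element $(s^n-1)/(s-1)$ of $\mathbb Z[s,s^{-1}]$ takes the value $n$ at $s=1$. Hence
$$\frac{s^n-1}{s-1}-n\in(s-1)\mathbb Z[s,s^{-1}]\subset D_s$$
by Proposition 1.3.2. The same holds for $s'$, so $n\in J$.

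Conversely, let $n\in J$. By Lemma 2.3.2, $(x,x')=(s^m,s'^m)$ for some $m\in\mathbb Z$. By Lemma 2.3.1, the two additional conditions imply
$$n\in\overline{k_0(s)}\cap\overline{k_0(s')}=k_0.$$
By the same lemma, the element $(s^m-1)/(s-1)-n$ of $k_0(s)$ vanishes at $s=1$. Hence $n=m\in\mathbb Z$.

**2.4.2.** We prove Theorem 2.1.2. Let $R$ be the ring generated by the coefficients of the equations defining $J$. Given $P\in\mathbb Z[n_1,\dots,n_r]$, we can effectively write a system over $R$ which expresses
$$P(n_1,\dots,n_r)=0,\qquad n_1,\dots,n_r\in J.$$
It has a solution in $K$ if and only if $P$ has a zero in $\mathbb Z^r$. The latter is undecidable by the theorem of Davis, Putnam, Robinson and Matiyasevich ([Ma]).

**2.4.3.** We prove Theorem 2.1.3. By Theorem 2.1.1 and Lagrange's four-square theorem, there is a formula $\psi(n;p)$ in the language of rings which defines $\mathbb N$ in $K$ for a suitable value of the tuple $p$. Call a tuple $p$ in $K$ *good* if the set defined by $\psi(\,\cdot\,;p)$ contains $0$ and $1$, is closed under $+$ and $\cdot$, and is a model of Robinson's arithmetic $Q$. Since $Q$ has finitely many axioms, this is a first-order condition on $p$.

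Let $\Sigma$ be the set of sentences of arithmetic which hold in the set defined by $\psi(\,\cdot\,;p)$ for every good $p$. It is a deductively closed extension of $Q$. It is consistent, because it holds in $\mathbb N$. If the theory of $K$ were decidable, then $\Sigma$ would be decidable. But $Q$ has no consistent decidable extension ([TMR]).

## 3. Abelian covers of curves

In this section we prove Proposition 2.2.1. Nothing from Section 2 is used.

### 3.1. Maps to a generic abelian variety

**3.1.1. Proposition.** *Let $\gamma\geq0$ and $g\ge1$ be integers such that $g(g+1)/2>2g+\gamma$. Let $A$ be a principally polarized complex abelian variety of dimension $g$ whose moduli point is generic over $\overline{\mathbb Q}$. Let $\pi\colon Y\to B$ be a possibly ramified Galois cover of smooth connected projective complex curves, with abelian group $G$, where $B$ has genus $\gamma$. Then every morphism $f\colon Y\to A$ is constant.*

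We assume that $f$ is not constant, and derive a contradiction in 3.1.2–3.1.4.

**3.1.2.** Choose a level $3$ structure on $A$. The data $Y,G,A,f$ are defined over a finitely generated extension of $\overline{\mathbb Q}$. Hence they spread out to smooth projective families over a smooth irreducible $\overline{\mathbb Q}$-variety $T$. The given data form the fiber at a point $o\in T(\mathbb C)$ lying over the generic point. The moduli map from $T$ to a component of $\mathcal A_{g,3}$ is dominant, and therefore smooth at $o$.

Let $V=H^1(A,\mathbb C)$ and $H=H^1(Y,\mathbb C)$, and decompose $H=\bigoplus_\chi H_\chi$ according to the characters of $G$. Let $f_\chi\colon V\to H_\chi$ be the components of $f^*$. They are the fibers at $o$ of morphisms of local systems on $T(\mathbb C)$ which respect the Hodge decompositions.

Since the moduli map is dominant, the monodromy group of $V$ has finite index in $\operatorname{Sp}_{2g}(\mathbb Z)$, and so acts irreducibly. As $f^*\ne0$, some $f_\chi$ is injective. By complex conjugation, $f_{\bar\chi}$ is also injective.

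Since $G$ is abelian, $\pi_*\Omega^1_Y$ is a direct sum of line bundles $\mathcal N_\chi$ on $B$, with $H^{1,0}_\chi=H^0(B,\mathcal N_\chi)$. Exchanging $\chi$ and $\bar\chi$ if necessary, we assume
$$\deg\mathcal N_\chi\le\deg\mathcal N_{\bar\chi}.$$
Put
$$U=f_\chi(V^{1,0}),\qquad U'=H^{1,0}_{\bar\chi}.$$
The cup product gives a perfect pairing between $H_\chi^{0,1}$ and $U'$. Let $W\subset U'$ be the annihilator of $f_\chi(V^{0,1})$. It has codimension $g$ in $U'$.

Let $UW\subset UU'$ be the subspaces of $H^0(Y,(\Omega_Y^1)^{\otimes2})$ spanned by the products. The multiplication $\mathcal N_\chi\otimes\mathcal N_{\bar\chi}\to\pi_*\big((\Omega^1_Y)^{\otimes2}\big)$ is injective. Hence we may also form these products in $H^0(B,\mathcal N_\chi\otimes\mathcal N_{\bar\chi})$.

**3.1.3.** We show that $\dim(UU'/UW)\ge g(g+1)/2$.

For a tangent vector $\xi$ at $o$, let $\theta_\xi$ denote the maps $V^{1,0}\to V^{0,1}$ and $H^{1,0}\to H^{0,1}$ induced by the Gauss–Manin connections. On $H^{1,0}$, this is the cup product with the Kodaira–Spencer class in $H^1(Y,T_Y)$ ([V] Chapter 10). By Serre duality, there is a linear form $\ell_\xi$ on $H^0(Y,(\Omega^1_Y)^{\otimes2})$, depending linearly on $\xi$, such that
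$$\ell_\xi(\omega\omega')=\int_Y\theta_\xi(\omega)\cup\omega'\qquad(\omega,\omega'\in H^{1,0}).$$
For $a\in V^{1,0}$ we have $\theta_\xi f_\chi(a)=f_\chi(\theta_\xi a)\in f_\chi(V^{0,1})$. Hence $\ell_\xi$ kills $UW$, and we obtain a linear map
$$\xi\longmapsto\ell_\xi|_{UU'}\in(UU'/UW)^*.$$

Suppose that $\xi$ is in the kernel of this map. Then $f_\chi(\theta_\xi a)$ is orthogonal to $U'$, and hence is zero, for all $a\in V^{1,0}$. Since $f_\chi$ is injective, $\theta_\xi$ vanishes on $V^{1,0}$. This means that $\xi$ is killed by the differential of the moduli map. That differential has rank $g(g+1)/2$, which proves the inequality.

**3.1.4.** We show that $\dim(UU'/UW)\le2g+\gamma$, by the base point free pencil trick.

Write $\mathcal N'=\mathcal N_{\bar\chi}$, and let $\mathcal N\subset\mathcal N_\chi$ be the invertible subsheaf generated by $U$. Since $B$ is a curve, two general elements $p_1,p_2\in U$ generate $\mathcal N$. They give an exact sequence
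$$0\to\mathcal N'\otimes\mathcal N^{-1}\to\mathcal N'\oplus\mathcal N'\to\mathcal N'\otimes\mathcal N\to0.$$
Thus $p_1U'+p_2U'$ has codimension at most $h^1(B,\mathcal N'\otimes\mathcal N^{-1})$ in $H^0(B,\mathcal N'\otimes\mathcal N)$, a space which contains $UU'$.

We have $\deg(\mathcal N'\otimes\mathcal N^{-1})\geq0$. By Serre duality, the above $h^1$ is the dimension of the space of sections of a line bundle of degree at most $2\gamma-2$. It is therefore at most $\gamma$.

Finally, $p_1W+p_2W$ is contained in $UW$ and has codimension at most $2g$ in $p_1U'+p_2U'$. This proves the inequality. Together with 3.1.3, it contradicts the assumption on $g$, and Proposition 3.1.1 follows.

### 3.2. Proof of Proposition 2.2.1

**3.2.1.** Fix a projective embedding of the smooth model $X$ of $F$. Let $\gamma$ be the genus of a general linear section of $X$ of dimension one (of $X$ itself if $\dim X=1$). Take $g$ and $A$ as in Proposition 3.1.1.

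A point of $A(F^{\rm ab})$ is a rational map $f\colon X'\dashrightarrow A$, where $X'$ is the normalization of $X$ in a finite abelian extension of $F$. Suppose that $f$ is not constant. Then $df$ does not vanish on a general tangent vector at a general point of $X'$.

A general one-dimensional linear section $B$ of $X$ is smooth and connected, and it passes through a general point of $X$ in a general direction. Hence $f$ restricts to a nonconstant rational map on some irreducible component of the inverse image of $B$ which dominates $B$. The normalization $Y$ of this component is an abelian cover of $B$, and the restriction of $f$ extends to a nonconstant morphism $Y\to A$. This contradicts Proposition 3.1.1.

This proves Proposition 2.2.1, and completes the proofs of the theorems in Section 2.1.

## 4. Complements

### 4.1. Abelian multisections

**4.1.1.** Let $F=\mathbb C(t)$. Then we can take $k_0=\overline{\mathbb Q}$, $\gamma=0$ and $g=4$. The equations defining $J$ do not depend on $K$. Their coefficients lie in $k_1(t)$, where $k_1\subset\mathbb C$ is a finitely generated field which contains $s,s'$ and over which $A^\circ$ and $h$ of Corollary 2.2.2 are defined. Applying 2.4.2 to the smallest and to the largest possible $K$ gives the following.

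**4.1.2. Corollary.** *To each polynomial $P$ with integer coefficients one can effectively associate an affine scheme $V_P$ of finite type over $k_1(t)$ with the following properties.*

(i) *If $P$ has an integer zero, then $V_P$ has a point over a finite multiquadratic extension of $\mathbb C(t)$.*

(ii) *If $P$ has no integer zero, then $V_P$ has no point over any abelian extension of $\mathbb C(t)$.*

In particular, no algorithm decides whether a family over $\mathbb P^1_{\mathbb C}$, defined over $k_1$, acquires a rational section over some abelian cover of $\mathbb P^1_{\mathbb C}$.

### 4.2. Other fields

**4.2.1.** The theorems hold with $\mathbb C$ replaced by any algebraically closed field $k$ of characteristic $0$ and of infinite transcendence degree over $\mathbb Q$. The complex topology was used only in Proposition 3.1.1. A counterexample to that proposition over $k$ would be defined over a countable algebraically closed subfield, which embeds in $\mathbb C$. The proof does not cover $k=\overline{\mathbb Q}$, since the choices of $s,s'$ and $A$ require transcendental constants.

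**4.2.2.** The proof does not apply to $\mathbb C(t)$ itself. The point of $E_q(K)$ underlying Proposition 1.3.2 is a sum of points defined over different multiquadratic extensions of $\mathbb C(t)$. As $n$ varies in 2.4.1, the construction gives no bound on the degree of their compositum. It therefore cannot be carried out in a family of finite extensions of bounded degree, which is what one could interpret in $\mathbb C(t)$.
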